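\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bS{\mathbb{S}}

\begin{document}

\title{Bounds on the Brownian intersection exponents in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exponent $\xi(k,m)$ that governs the probability that $k$
Brownian paths in $\bR^3$ avoid $m$ others. We prove that $\xi(1,1)<7/8$,
so that the cut points of a Brownian path have dimension greater than $9/8$.
The previous explicit bound was within about $10^{-4}$ of $1$. We also
determine the growth of the exponents in $m$: for each fixed $k$ we have
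$\xi(k,m)=m/(2\log m-4\log\log m+O(1))$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Start $k+m$ independent Brownian motions on the unit sphere and run them to
distance $r$. The probability that the first $k$ paths miss the other $m$ is
$r^{-\xi(k,m)+o(1)}$, and $\xi(k,m)$ is called the intersection exponent.
The case $k=m=1$ is the basic one. Lawler \cite{La96a,La96b} showed that it
determines the dimension of the set of cut points of Brownian motion, as well
as the number of cut times of simple random walk. In the plane the exponents
were computed by Lawler, Schramm and Werner \cite{LSW}.

In three dimensions one value is known, namely $\xi(1,2)=1$
\cite{La89,BL1}. Simulations suggest that $\xi(1,1)\approx0.58$ \cite{BLP}.
Work of Burdzy and Lawler \cite{BL2} and of Lawler \cite{La96a,La98} gives
$1/2<\xi(1,1)<1$, and it has been a long-standing problem to narrow this
interval by a substantial amount. The closest earlier result is due to Liu
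\cite{Liu}, who recently made the upper bound explicit. His bound is about
$10^{-4}$ below $1$, and he uses it to show that the growth exponent of
loop-erased random walk is at least $1.0001$.

In their study of the uniform spanning forest, Barlow and J\'arai
\cite[Proposition 3.11 and Section 5.1]{BJ} bound the probability that a path
is unusually thin as follows. They cut space into concentric shells, and show
by a second moment computation that, whatever the past, the piece of the path
in the next shell has a fair chance of having large capacity. They then
multiply over the shells, and choose the thickness of the shells to suit the
deviation at hand. Here we apply this idea to Brownian motion in $\bR^3$, with
the logarithmic capacity of the set in which the piece meets the inner sphere
of its shell. For this set the second moment computation can be done exactly,
and Carleman's method \cite{Car,FH} turns the outcome into a bound on
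avoidance probabilities without losing a constant factor in each shell.

We obtain two results. Theorem \ref{T:main} states that
\[
 \xi(1,1)<\tfrac78 .
\]
Theorem \ref{T:many} states that for each fixed $k$, as $m\to\infty$,
\[
 \xi(k,m)=\frac{m}{2\log m-4\log\log m+O(1)} .
\]
We are not aware of an earlier determination of this growth rate. We do not
improve the lower bound on $\xi(1,1)$, and its exact value remains unknown.

\section{Notation}\label{sec:notation}

{\bf Sets and measures.}
Let $\bS$ be the unit sphere in $\bR^3$, with its uniform probability measure.
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner
product of $L^2(\bS)$, and $\nabla_{\bS}$ for the gradient on $\bS$. For
$t\in\bR$ and $K\subset\bR^3$ put
\[
 D_t=\{x:|x|\le e^t\},\qquad K_t=\{\theta\in\bS: e^t\theta\in K\}.
\]
Let $P_\ell$ be the Legendre polynomial of degree $\ell$, and let
\[
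 \lambda_\ell=\ell(\ell+1),\qquad
 c_\ell=\frac{2\ell+1}{\lambda_\ell}=\frac1\ell+\frac1{\ell+1}\quad(\ell\ge1).
\]
The spherical harmonics of degree $\ell$ form the eigenspace of
$-\Delta_{\bS}$ with eigenvalue $\lambda_\ell$, and the orthogonal projection
onto this space has kernel $(2\ell+1)P_\ell(\theta\cdot\theta')$. For a
probability measure $\mu$ on $\bS$ define
\[
 p_\ell(\mu)=\iint P_\ell(\theta\cdot\theta')\,\mu(d\theta)\mu(d\theta')\in[0,1],
 \qquad
 R(\mu)=\sum_{\ell\ge1}c_\ell\,p_\ell(\mu)\in[0,\infty].
\]
We call $R(\mu)$ the energy of $\mu$. It is a normalisation of the logarithmic
energy, and is invariant under rotations.

\medskip\noindent
{\bf Processes.}
Let $B,B^1,B^2,\dots$ be independent Brownian motions in $\bR^3$, each started
uniformly on $\bS$. Let $T_t$ be the time at which $B$ first hits
$\partial D_t$, and let $\Gamma_t=B[0,T_t]$. Define $\Gamma^i_t$ from $B^i$ in
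the same way. Then
\begin{equation}\label{e:def}
 \xi(k,m)=-\lim_{n\to\infty}\frac1n\log
 \bP\Big(\bigcup_{i=1}^k\Gamma^i_n\cap\bigcup_{i=k+1}^{k+m}\Gamma^i_n=\emptyset\Big).
\end{equation}
Our two theorems use only two known facts about these exponents: that the
limit in \eqref{e:def} exists, and that
\begin{equation}\label{e:12}
 \xi(1,2)=1 .
\end{equation}
See \cite{La89,BL1,La98}. If we set
\[
 Z_n=\bP(\Gamma^1_n\cap\Gamma_n=\emptyset\mid B),
\]
then for $k=1$ the probability in \eqref{e:def} equals $\bE Z_n^m$.

We use the skew product representation \cite[Section 7.15]{IM}. In the time
scale $u=\int_0^s|B_r|^{-2}dr$ we have $B_s=e^{Y_u}\Theta_u$. Here $Y$ is a
real Brownian motion with drift $1/2$ started at $0$, and $\Theta$ is an
independent diffusion on $\bS$ with generator $\frac12\Delta_{\bS}$. Let
$\sigma_t$ be the time at which $Y$ first hits $t$, and let $L^t_u$ be the
jointly continuous local time of $Y$ at level $t$.

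\medskip\noindent
{\bf Constants.} The letter $C$ stands for a finite constant, not necessarily
the same at each occurrence. It is absolute, except in Theorem \ref{T:many},
where it may depend on $k$.

\section{Properties of the path in a shell}\label{sec:shell}

This section leads up to Proposition \ref{P:shells}, a lower bound on
$\xi(1,m)$ in terms of a single shell. It will be applied with $m=34$ in
Section \ref{sec:ub}, and with $m\to\infty$ in Section \ref{sec:many}.

We start with two deterministic facts. The first is a form of Carleman's
inequality \cite{Car,FH}. We include the proof because our obstacle is an
arbitrary compact set.

\begin{lemma}\label{L:carleman}
Let $n\ge1$, let $K\subset D_{n-1}$ be compact, and let
$\alpha:[0,n-1]\to[0,1]$ be measurable. Suppose that for almost every $t$,
every Lipschitz function $f$ on $\bS$ that vanishes on $K_t$ satisfies
$\|\nabla_{\bS}f\|^2\ge\alpha(t)(1+\alpha(t))\|f\|^2$. Then
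\[
 \bP(\Gamma_n\cap K=\emptyset)\le\sqrt2\,\exp\Big(-\int_0^{n-1}\alpha(t)\,dt\Big).
\]
\end{lemma}

\begin{proof}
We can write $K$ as a decreasing intersection of compact sets with smooth
boundary, contained in the interior of $D_n$. Since $\Gamma_n$ is compact, it
is enough to prove the bound for one such set $K'\supset K$.

Let $h(x)$ be the probability that Brownian motion from $x\in D_n$ reaches
$\partial D_n$ before $K'$. Then $h=0$ on $K'$, and on $D_n\setminus K'$ it is
harmonic and smooth up to the boundary. Hence $h$ is Lipschitz, $h^2$ has a
Lipschitz gradient, and $\Delta(h^2)=2|\nabla h|^2$ in the interior of $D_n$,
in the sense of distributions. Put $h_t(\theta)=h(e^t\theta)$ and
$H(t)=\|h_t\|^2$. As $h^2$ is subharmonic, $H$ is nondecreasing. Let
\[
 J(t)=\tfrac12\big(H'(t)+H(t)\big)
     =\langle h_t,\partial_th_t\rangle+\tfrac12\|h_t\|^2 .
\]
This function is locally Lipschitz. We have
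$|x|^2\Delta=\partial_t^2+\partial_t+\Delta_{\bS}$, so for almost every $t<n$,
\[
 J'(t)=\|\partial_th_t\|^2+\|\nabla_{\bS}h_t\|^2 .
\]
In particular $J$ is nondecreasing. The function $h_t$ vanishes on $K_t$.
Therefore, for almost every $t\in[0,n-1]$,
\[
 J'(t)\ge\|\partial_th_t\|^2+\alpha(t)^2\|h_t\|^2+\alpha(t)\|h_t\|^2
 \ge2\alpha(t)J(t),
\]
and so $J(0)\le J(n-1)\exp(-2\int_0^{n-1}\alpha)$. Since $0\le H\le1$, we have
$J(n-1)\le\int_{n-1}^nJ\le1$. On the other hand
$2J(0)\ge H(0)\ge\bP(\Gamma_n\cap K'=\emptyset)^2$, and the lemma follows.
\end{proof}

The second fact is an explicit version of the familiar bound of a principal
eigenvalue by a capacity. For $R\in[0,\infty)$ let $a=a(R)$ be the solution in
$(0,1)$ of
\begin{equation}\label{e:a}
 \frac1V=R+\frac{2V}{2-V},\qquad\text{where } V=a(1+a),
\end{equation}
and let $a(\infty)=0$. The solution exists and is unique, because
$1/V-2V/(2-V)$ decreases from $+\infty$ to $-\infty$ on $(0,2)$. The function
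$a(R)$ is decreasing, and $R=0$ corresponds to $V=(\sqrt{17}-1)/4$. Thus we
always have
\begin{equation}\label{e:range}
 V<0.79,\qquad a<0.52 .
\end{equation}

\begin{lemma}\label{L:eigen}
Let $\mu$ be a probability measure on $\bS$, and let $a=a(R(\mu))$. If $f$ is
Lipschitz and $\int f\,d\mu=0$, then
$\|\nabla_{\bS}f\|^2\ge a(1+a)\|f\|^2$.
\end{lemma}

\begin{proof}
We may assume $R(\mu)<\infty$. Write $V=a(1+a)$ and $p_\ell=p_\ell(\mu)$, and
let $f_\ell$ be the component of $f$ of degree $\ell$. The formula for the
projection kernel gives
$|\int f_\ell\,d\mu|^2\le(2\ell+1)p_\ell\|f_\ell\|^2$. The Poisson integrals
$\sum_\ell r^\ell f_\ell$ converge to $f$ uniformly as $r\uparrow1$, so the
constant $f_0$ satisfies $|f_0|\le\sum_{\ell\ge1}|\int f_\ell\,d\mu|$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
 f_0^2\le\Big(\sum_{\ell\ge1}\frac{(2\ell+1)p_\ell}{\lambda_\ell-V}\Big)
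         \Big(\sum_{\ell\ge1}(\lambda_\ell-V)\|f_\ell\|^2\Big).
\end{equation}
For $\ell\ge1$ we have $\lambda_\ell\ge2$, and hence
\[
 \frac1{\lambda_\ell-V}\le\frac1{\lambda_\ell}+\frac{2V}{2-V}\,\frac1{\lambda_\ell^2}.
\]
Also $p_\ell\le1$ and
$\sum_{\ell\ge1}(2\ell+1)\lambda_\ell^{-2}=\sum_{\ell\ge1}(\ell^{-2}-(\ell+1)^{-2})=1$.
So by \eqref{e:a} the first factor in \eqref{e:CS} is at most $1/V$. Then
\eqref{e:CS} says that $V\|f\|^2\le\sum_\ell\lambda_\ell\|f_\ell\|^2$, which is
the claim.
\end{proof}

We now introduce the shells. Fix a thickness $w>0$. For $t\ge0$ define
\[
 \mu_t=\frac1{L^t_{\sigma_{t+w}}}\int_{\sigma_t}^{\sigma_{t+w}}\delta_{\Theta_u}\,dL^t_u,
 \qquad R_t=R(\mu_t).
\]
Thus $\mu_t$ is a probability measure carried by the directions in which $B$
visits $\partial D_t$ before it reaches $\partial D_{t+w}$. For each $t$ the
denominator is almost surely positive; should it vanish we put $R_t=\infty$.
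The dependence on $w$ is suppressed in the notation.

\begin{lemma}\label{L:iid}
For each $t\ge0$ the random variables $R_t,R_{t+w},R_{t+2w},\dots$ are
independent, and each has the law of $R_0$.
\end{lemma}

\begin{proof}
The variable $R_t$ is determined by the path of $B$ between times $T_t$ and
$T_{t+w}$. By the strong Markov property and scaling, its conditional law
given $B$ up to time $T_t$ is the law of $R_0$ for a Brownian motion started at
$e^{-t}B_{T_t}$. By rotation invariance this law does not depend on the
starting point.
\end{proof}

Next comes the second moment computation. It rests on the fact, familiar from
Spitzer's construction of the Cauchy process \cite{Sp}, that a Brownian motion
observed on a level set is a Markov process in the local time scale. For $y>0$
let
\begin{equation}\label{e:M}
 M(y)=2\int_0^1\frac{1-v}{1-v+vy}\,dv=\frac{2(y\log y-y+1)}{(y-1)^2},
\end{equation}
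with $M(1)=1$. The integral shows that $M$ is positive, decreasing and convex.

\begin{lemma}\label{L:twopoint}
For $\ell\ge1$ we have
\[
 \bE\,p_\ell(\mu_0)=M(y_\ell),\qquad\text{where}\quad
 y_\ell=\frac{(2\ell+1)(1-e^{-w})}{1-e^{-(2\ell+1)w}} .
\]
\end{lemma}

\begin{proof}
Let $L=L^0_{\sigma_w}$ and $\tau_x=\inf\{u:L^0_u>x\}$. For $\ell\ge0$ put
$\varepsilon_\ell=e^{-(2\ell+1)w}$ and
$\kappa_\ell=(2\ell+1)/(2(1-\varepsilon_\ell))$. We first show that
\begin{equation}\label{e:sub}
 \bE\big(e^{-\lambda_\ell\tau_x/2};\,L>x\big)=e^{-\kappa_\ell x},\qquad x\ge0 .
\end{equation}
Define
\[
 g(y)=e^{\ell y}\quad(y\le0),\qquad
 g(y)=\frac{e^{-(\ell+1)y}-\varepsilon_\ell e^{\ell y}}{1-\varepsilon_\ell}\quad(0\le y\le w).
\]
Then $g$ is bounded, $g(0)=1$, $g(w)=0$, and $g''+g'=\lambda_\ell g$ away from
$0$. Moreover $g'(0-)-g'(0+)=2\kappa_\ell$. By the It\^o--Tanaka formula,
\[
 g(Y_u)\exp\big(\kappa_\ell L^0_u-\lambda_\ell u/2\big)
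\]
is a local martingale up to time $\sigma_w$. It is bounded up to time
$\tau_x\wedge\sigma_w$, and optional stopping at this time gives
\eqref{e:sub}. The case $\ell=0$ says that $L$ is exponential with rate
$\kappa_0$.

Since $\Theta$ is independent of $Y$, and
$\bE P_\ell(\Theta_u\cdot\Theta_{u'})=e^{-\lambda_\ell|u-u'|/2}$, we have
\[
 \bE\,p_\ell(\mu_0)=2\int_0^\infty\!\!\int_0^\infty
 \bE\Big(L^{-2}e^{-\lambda_\ell(\tau_{x_1+x_2}-\tau_{x_1})/2};\,L>x_1+x_2\Big)\,dx_1dx_2 .
\]
Apply the strong Markov property at $\tau_{x_1}$ and at $\tau_{x_1+x_2}$, and
write $x_3=L-x_1-x_2$. By \eqref{e:sub} this gives
\[
 \bE\,p_\ell(\mu_0)=2\int_{(0,\infty)^3}
 \frac{e^{-\kappa_0x_1}\,e^{-\kappa_\ell x_2}\,\kappa_0e^{-\kappa_0x_3}}{(x_1+x_2+x_3)^2}
 \,dx_1dx_2dx_3 .
\]
The integrand depends only on $z=x_1+x_2+x_3$ and $v=x_2/z$, and in these
variables Lebesgue measure becomes $z^2(1-v)\,dz\,dv$. Integrating over $z$ we
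obtain $M(\kappa_\ell/\kappa_0)$, and $\kappa_\ell/\kappa_0=y_\ell$.
\end{proof}

\begin{corollary}\label{C:tail}
Let $b=2(1-e^{-w})$, and let $N$ be an integer with $bN>1$. Then
\[
 \sum_{\ell\ge N}c_\ell\,\bE\,p_\ell(\mu_0)
 \le\Big(1+\frac1{4N(N+1)}\Big)\frac{4\log(bN)}{bN-1}.
\]
\end{corollary}

\begin{proof}
Put $x_\ell=\ell+\frac12$. Then $y_\ell\ge bx_\ell$ and
$c_\ell=(1+1/(4\lambda_\ell))\,2/x_\ell$. The function $M(bx)/x$ is convex,
being a product of positive decreasing convex functions. So its value at
$x_\ell$ is at most its integral over $[\ell,\ell+1]$. By Lemma
\ref{L:twopoint} the sum is therefore at most
\[
 2\Big(1+\frac1{4\lambda_N}\Big)\int_{bN}^\infty\frac{M(y)}y\,dy .
\]
By \eqref{e:M}, the integrand is the derivative of $-2(\log y)/(y-1)$.
\end{proof}

We can now multiply over the shells.

\begin{proposition}\label{P:shells}
For all $m\ge1$ and $w>0$,
\[
 \xi(1,m)\ge-\frac1w\log\bE\exp\big(-mw\,a(R_0)\big).
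\]
\end{proposition}

\begin{proof}
Let $n$ be large and $N=\lfloor(n-1)/w\rfloor-1$. Condition on $B$, and let
$K=\Gamma_{n-1}$. For almost every $t\in[0,Nw]$ the measure $\mu_t$ is defined
and is carried by $K_t$, because $t+w\le n-1$. By Lemma \ref{L:eigen} we may
apply Lemma \ref{L:carleman} to $B^1$, with $\alpha(t)=a(R_t)$ for $t\le Nw$
and $\alpha(t)=0$ otherwise. This gives
\[
 Z_n^m\le2^{m/2}\exp\Big(-m\int_0^{Nw}a(R_t)\,dt\Big)
 =2^{m/2}\exp\Big(-\frac1w\int_0^w\sum_{j=0}^{N-1}mw\,a(R_{t+jw})\,dt\Big).
\]
By Jensen's inequality for the average over $t$, and then Lemma \ref{L:iid},
\[
 \bE Z_n^m\le\frac{2^{m/2}}w\int_0^w\bE\prod_{j=0}^{N-1}e^{-mw\,a(R_{t+jw})}\,dt
 =2^{m/2}\big(\bE e^{-mw\,a(R_0)}\big)^N .
\]
Since $N/n\to1/w$, the proposition follows.
\end{proof}

\section{Upper bound on $\xi(1,1)$}\label{sec:ub}

By H\"older's inequality $\xi(1,m)$ is concave in $m$. This is a standard tool
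in the subject; see \cite{BL2,La98}. In view of \eqref{e:12}, a lower bound at
any $m>2$ yields an upper bound at $m=1$.

\begin{theorem}\label{T:main}
We have $\xi(1,34)>5$. Consequently
\[
 \xi(1,1)<\frac78 .
\]
\end{theorem}

For the proof we need an inequality that reduces the expectation in
Proposition \ref{P:shells} to $\bE R_0$.

\begin{lemma}\label{L:linear}
For $s>3$ and $R\in[0,\infty]$,
\[
 e^{-s\,a(R)}\le\frac{R}{e(s-1)}+\frac4{e^2(s-3)^2}.
\]
\end{lemma}

\begin{proof}
Assume $R<\infty$, and let $a$ and $V$ be as in \eqref{e:a}. The function
$1-\frac12x(1+x)-e^{-x}$ is concave, vanishes at $x=0$, and is positive at
$x=0.52$. By \eqref{e:range} it is nonnegative at $x=a$, that is,
$2/(2-V)\le e^a$. Also $V\le ae^a$. Hence \eqref{e:a} gives
\[
 1=RV+\frac{2V^2}{2-V}\le R\,ae^a+a^2e^{3a}.
\]
Multiply by $e^{-sa}$, and use the bounds $ae^{-qa}\le1/(eq)$ and
$a^2e^{-qa}\le4/(eq)^2$, valid for $q>0$.
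\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $w=\log(4/3)$. In Lemma \ref{L:twopoint} we then have
\[
 y_1=\frac{48}{37}>1.29,\qquad y_2=\frac{1280}{781}>1.63,\qquad
 y_3=\frac{28672}{14197}>2,
\]
and \eqref{e:M} gives
\[
 M(1.29)<0.916,\qquad M(1.63)<0.839,\qquad M(2)<0.773 .
\]
For $\ell\ge4$ we use Corollary \ref{C:tail} with $b=1/2$ and $N=4$. We obtain
\[
 \bE R_0\le\frac32(0.916)+\frac56(0.839)+\frac7{12}(0.773)
 +\frac{81}{80}\,4\log2<5.34 .
\]
Let $m=34$, so that $s=mw>9.78$. Then $1/(e(s-1))<0.0419$ and
$4/(e^2(s-3)^2)<0.0118$. By Lemma \ref{L:linear},
\[
 \bE e^{-mw\,a(R_0)}\le(0.0419)(5.34)+0.0118<0.236<\frac{243}{1024}=e^{-5w}.
\]
Proposition \ref{P:shells} now gives $\xi(1,34)>5$.

By H\"older's inequality,
$\bE Z_n^2\le(\bE Z_n)^{32/33}(\bE Z_n^{34})^{1/33}$. Together with
\eqref{e:12} this gives
\[
 33=33\,\xi(1,2)\ge32\,\xi(1,1)+\xi(1,34)>32\,\xi(1,1)+5,
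\]
so that $\xi(1,1)<28/32$.
\end{proof}

Recall that $B_s$ is a cut point of $B[0,1]$ if
$B[0,s]\cap B(s,1]=\emptyset$.

\begin{corollary}\label{C:cut}
(a) Almost surely, the set of cut points of a Brownian path $B[0,1]$ in
$\bR^3$ has Hausdorff dimension greater than $9/8$.\\
(b) If $S$ and $S'$ are independent simple random walks on $\bZ^3$ started at
the origin, then for all large $n$,
\[
 \bP\big(S[0,n]\cap S'[1,n]=\emptyset\big)\ge n^{-7/16}.
\]
\end{corollary}

\begin{proof}
The dimension in (a) is almost surely $2-\xi(1,1)$, by \cite{La96a}. The
probability in (b) lies between two positive constant multiples of
$n^{-\xi(1,1)/2}$, by \cite{La96b}. Both claims now follow from Theorem
\ref{T:main}.
\end{proof}

\section{Bounds for many paths}\label{sec:many}

When $m$ is large we apply Proposition \ref{P:shells} with thin shells. The
resulting bound turns out to match the one obtained by confining $k$ paths to
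a narrow cone.

\subsection{An energy estimate}

\begin{lemma}\label{L:expmom}
Let $0<w\le1$ and $r=2\log(1/w)$. Then
\[
 \bE\exp\big((R_0-r)^+/8\big)\le C .
\]
\end{lemma}

\begin{proof}
Let $x\ge2$ and $N=\lceil x/w\rceil$. As $p_\ell\le1$,
\[
 \sum_{\ell=1}^{N-1}c_\ell\,p_\ell(\mu_0)\le1+2\log N\le r+2\log x+3 .
\]
In Corollary \ref{C:tail} we have $b\ge w$, so $bN\ge x$. The sum of the
remaining terms of $R_0$ therefore has expectation at most $Cx^{-1/2}$. By
Markov's inequality,
\[
 \bP(R_0>r+2\log x+4)\le Cx^{-1/2}.
\]
Thus $\bP(R_0-r>y)\le Ce^{-y/4}$ for all $y\ge0$, which implies the lemma.
\end{proof}

\subsection{Asymptotics of $\xi(k,m)$}

\begin{theorem}\label{T:many}
For each $k\ge1$ there is a constant $C$ such that, for all large $m$,
\[
 \Big|\,\xi(k,m)-\frac{m}{2\log m-4\log\log m}\,\Big|\le\frac{Cm}{(\log m)^2}.
\]
\end{theorem}

\begin{proof}
Put $\delta=(\log m)^2/m$. Then $2\log(1/\delta)=2\log m-4\log\log m$, and the
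error allowed is $C/\delta$. Adding a constant to the denominator changes the
main term by at most $C/\delta$.

\smallskip\noindent
\emph{Lower bound.} Since $\xi(k,m)\ge\xi(1,m)$, we may take $k=1$. Let
$w=\delta/8$, $r=2\log(1/w)$ and $s=mw$. For large $m$ we have $w\le1$ and
$r\ge\log m$, so $s\le r^2/8$. By \eqref{e:a} and \eqref{e:range},
\[
 \frac1{a(R)}=\frac1V+\frac1{1+a(R)}\le R+3 .
\]
The function $1/x$ lies above its tangent at $x=r$, and so
\[
 s\,a(R_0)\ge\frac sr-\frac s{r^2}(R_0+3-r)\ge\frac sr-\frac{(R_0-r)^++3}8 .
\]
Lemma \ref{L:expmom} gives $\bE e^{-s\,a(R_0)}\le Ce^{-s/r}$. By Proposition
\ref{P:shells},
\[
 \xi(1,m)\ge\frac mr-\frac Cw\ge\frac m{2\log(1/\delta)}-\frac C\delta .
\]

\smallskip\noindent
\emph{Upper bound.} We use the standard comparison with cones. Let
$U\subset\bS$ be an open spherical cap. Let $\psi>0$ be its principal Dirichlet
eigenfunction, and write the eigenvalue as $\gamma(1+\gamma)$, with
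$\gamma=\gamma(U)>0$. The function $|x|^\gamma\psi(x/|x|)$ is harmonic in the
cone over $U$ and vanishes on its boundary. By optional stopping, $\Gamma_n$
lies in this cone with probability at least $c(U)e^{-\gamma n}$, where
$c(U)>0$.

Let $\varphi\in[0,\pi]$ be the polar angle on $\bS$, and take
$U=\{\varphi<\delta\}$ and $U'=\{\varphi>\delta\}$. The two cones are disjoint,
so
\begin{equation}\label{e:cones}
 \xi(k,m)\le k\gamma(U)+m\gamma(U').
\end{equation}
The test function $(\delta-\varphi)^+$ shows that $\gamma(U)\le C/\delta$.

To bound $\gamma(U')$, note that $v=\sin^2(\varphi/2)$ is uniformly
distributed on $[0,1]$, and that $|\nabla_{\bS}v|^2=v(1-v)$. Let
$\varepsilon=\sin^2(\delta/2)$ and $A=\log(1/\varepsilon)\ge2\log(1/\delta)$.
The test function $f=\log^+(v/\varepsilon)$ satisfies
\[
 \|\nabla_{\bS}f\|^2=\int_\varepsilon^1\frac{1-v}v\,dv\le A,\qquad
 \|f\|\ge\int_\varepsilon^1\log(v/\varepsilon)\,dv\ge A-1 .
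\]
Hence, for large $m$, we have $\gamma(U')\le A/(A-1)^2\le1/(A-2)$. Now
\eqref{e:cones} gives
\[
 \xi(k,m)\le\frac C\delta+\frac m{2\log(1/\delta)-2}
 \le\frac m{2\log(1/\delta)}+\frac C\delta ,
\]
which finishes the proof.
\end{proof}

\begin{remark}
Proposition \ref{P:shells} and Theorem \ref{T:many} hold, with the same proofs,
for the exponents $\xi(k,\lambda)$ with real $\lambda$ studied in \cite{La98}.
The interpolation in Theorem \ref{T:main} then gives
$\xi(1,\lambda)<\frac34+\frac\lambda8$ for $0<\lambda<2$.
\end{remark}

\end{document}
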